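\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\boT}{\mathcal{T}}
\newcommand{\boD}{\mathcal{D}}
\newcommand{\boR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}{Fact}

\title{Curvature and radius estimates for constant mean curvature surfaces
with zero flux and uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove intrinsic curvature and radius estimates for embedded surfaces of
$\R^3$ with nonzero constant mean curvature and zero flux. The constants do not
depend on the topology. It follows that the round sphere is the only complete
surface of this kind.
\end{abstract}

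\section*{Introduction}

Surfaces of constant mean curvature carry a conserved quantity. Let
$M\subset\R^3$ have constant mean curvature $H$, with position vector $x$ and
unit normal $N$ chosen so that $\Delta x=-2HN$. Then the vector valued form
$$\omega=(N-Hx)\times dx$$
is closed. Its period along a cycle is the \emph{flux} of this cycle (see
\cite{KKS}), and $M$ has \emph{zero flux} if $\omega$ is exact. By an
\emph{$H$-surface} we mean a connected embedded surface with constant mean
curvature $H>0$. It need not be proper.

Disks have zero flux, and their theory is well developed. W.~Meeks \cite{Me}
proved that a simply connected properly embedded $H$-surface is a sphere.
W.~Meeks and G.~Tinaglia \cite{MT2,MT3} removed the properness by proving
curvature and radius estimates for disks. In \cite{MT2} they also obtain an
extrinsic curvature estimate for zero flux surfaces of genus zero, with a
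constant depending on the number of boundary components. These estimates rest
on the theory of T.~Colding and W.~Minicozzi \cite{CM1,CM2} and on the uniqueness
of the helicoid \cite{MR1}, so they need a bound on the topology.

It is natural to ask whether zero flux alone is enough, and in particular
whether a complete $H$-surface with zero flux must be a sphere. This question is
also tied to Meeks' rigidity conjecture (see \cite{MT1}), because a surface
that can be deformed isometrically without changing $H$ has zero flux
\cite{ST}. To our knowledge it has remained open.

We answer it in full. If $M$ is a compact $H$-surface with zero flux and nonempty
boundary, of any topological type, then every $p\in M$ satisfies
$$
d(p,\partial M)\le \frac{C}{H},\qquad |A|(p)\le \frac{C}{H^3\,d(p,\partial M)^4}.
$$
Here $d$ is the intrinsic distance and $C$ is a universal constant (Theorems
\ref{curv} and \ref{rad}). Hence a complete $H$-surface with zero flux is a
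round sphere (Theorem \ref{uni}).

The idea is to slide a chord through the mean convex side of the surface. A
primitive of $\omega$ attaches a vector $V$ to each chord, and a maximum
principle compares $V$ with the length of the chord. Near a point of large
curvature, this produces two sheets that face each other, are very close, and
have $V$ large. We follow these sheets until the gap between them is too wide for
its thickness.

Maximum principles for functions of two points are used in a similar spirit in
\cite{Br,AL}. That embeddedness forces flux is a theme of \cite{CMW,LR}. The plan
of extending close sheets until the mean curvature gives a contradiction is that
of \cite{MT2}. Our Lemmas \ref{comp} and \ref{one} are weak analogues, for
arbitrary topology, of the chord-arc bound of \cite{CM2} and the one-sided
curvature estimate of \cite{CM1}. We do not use the results of
\cite{CM1,CM2,MT2,MT3}, nor the uniqueness of the helicoid.

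Section \ref{close} studies sheets that are close to each other. Section
\ref{seccurv} contains the curvature estimate. The radius estimate and the
uniqueness of the sphere are proved in Section \ref{secrad}.

\section{Close sheets}\label{close}

The goal of this section is Proposition \ref{flat}: two parts of a zero flux
surface that are close in space, but far apart in the surface, are nearly flat.

We begin with some notation. Here $M$ is a compact $H$-surface, $x_p$ is the position
of $p\in M$, $D(p,t)$ is the closed intrinsic disk and $B(y,t)$ is the open ball
of $\R^3$. The \emph{inner side} of $M$ is the side to which $-N$ points. The letters
$C$ and $c$ denote positive constants that may change from line to line. We put
$$
r(p)=\sup\{t\le d(p,\partial M)\ :\ |A|\le 1/t\text{ on }D(p,t)\}.
$$
This function is $1$-Lipschitz. For $t\le c\,r(p)$, a neighborhood of $p$ is a
graph over the disk of radius $t$ in $T_pM$, with height at most $Ct^2/r(p)$. We
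call it the \emph{sheet} at $p$.

Fix a small universal $\eta_0>0$. Let $\boT$ be the set of pairs $\xi=(p,q)$ of points of $M$ such that
$$
x_q=x_p-uN_p,\qquad 0<u<\eta_0\rho,\qquad\text{where }\rho=\min(r(p),r(q)).
$$
As $M$ is embedded, the sheets of radius $c\rho$ at $p$ and $q$ are disjoint. So
both are graphs over $T_pM$, and $N_q$ is close to $\pm N_p$. We say that $\xi$ is
\emph{opposite} if $N_p\cdot N_q<0$. The set $\boT$ is a surface and
$\xi\mapsto p$ is a local diffeomorphism, by which we pull back the metric of
$M$. We have $|dq|\le 2|dp|$ on $\boT$.

The difference $w>0$ of the two graphs solves a uniformly elliptic equation
$\Div(a\nabla w)=0$, or $\Div(a\nabla w)=-4H$ in the opposite case. The Harnack
inequality and interior estimates give
\begin{equation}\label{harn}
|\nabla u|\le Cu/\rho\quad\text{on }\boT,\qquad u\ge cH\rho^2\quad\text{at opposite points}.
\end{equation}
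They also give the usual compactness. Suppose that $u/\rho\to0$ at points $\xi_n$, and
dilate so that $\rho(\xi_n)=1$. Then a subsequence of $u/u(\xi_n)$ converges
smoothly to a positive function on the limit sheet, which satisfies
\begin{equation}\label{jac}
\Delta u+|A|^2u\le 0 .
\end{equation}

\begin{lem}\label{layer}
For each $a\ge1$ there are $\eta\in(0,\eta_0/2)$ and $c>0$ with the following
property. Let $\xi_0\in\boT$, $u_0=u(\xi_0)$, $U\ge 2u_0$ and $0<T\le(U/u_0)^a$.
Assume that $\rho\ge\max(1,u/\eta)$ along every path of $\boT$ that starts at
$\xi_0$, has length at most $T$ and satisfies $u\le U$. Then $\rho(\xi_0)\ge cT$.
\end{lem}

\begin{proof}
Let $g$ be the metric of $\boT$. Put $\lambda=(1+u/u_0)^a$ and
$\tilde g=\lambda^2g$. By \eqref{harn}, on a path as in the statement, $u$ needs a
length at least $c$ to go from $U/2$ to $U$. The corresponding $\tilde g$-length is at
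least $c(U/2u_0)^a$. So there is $\tilde T=c_1T$, with $c_1=c_1(a)$, such that the
assumption applies to all paths from $\xi_0$ of $\tilde g$-length at most
$\tilde T$. These paths stay a definite distance away from the edge of $\boT$.
Hence the closed $\tilde g$-disk of center $\xi_0$ and radius $\tilde T$ is
compact. On this disk, let $\xi_1$ be a maximum point of
$(\tilde T-\tilde d(\xi_0,\cdot))/(\lambda\rho)$. The maximum $\Lambda$ is at
least $\tilde T/(2^a\rho(\xi_0))$.

If the lemma is false, there is a sequence of examples with $\eta\to0$ and
$\Lambda\to\infty$. We dilate the surface and multiply $\lambda$ and $u$ by
constants, so that $\rho=\lambda=u=1$ at $\xi_1$. Then $\lambda\rho\ge1/2$ on the
$\tilde g$-disk of center $\xi_1$ and radius $\Lambda/2$. By \eqref{harn}, the
$\tilde g$-gradients of $\log u$ and $\log\lambda$ are bounded there.

A subsequence therefore converges to an immersed surface of constant mean curvature.
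It carries a positive solution $u$ of \eqref{jac}, and
$\tilde g=\lambda^2g$ is complete on it, where $\lambda=(\alpha+(1-\alpha)u)^a$ for some
$\alpha\in[0,1]$. Since $\log\lambda$ is superharmonic, the Gauss curvatures satisfy
$\lambda^2\tilde K\ge K\ge-|A|^2/2$. Thus $\tilde\Delta u-2\tilde Ku\le0$.

By \cite[Theorem 1 and Corollary 3]{FS}, no complete conformal metric on the disk
admits such a positive function. So the universal cover of the limit is not
conformally a disk, and the positive superharmonic function $u$ is constant. Then
$A=0$ and $g$ is complete. Both sheets converge to this plane on arbitrarily large
disks, which contradicts $\rho(\xi_1)=1$.
\end{proof}

In the next three statements, $T$ is larger than a universal constant.

\begin{lem}\label{comp}
Assume that $r\ge1$ on $D(p,T^5)$. Let $\Sigma$ be the component containing $p$ of the
intersection of $M$ with an open ball of radius $T$. Then $\Sigma\subset D(p,T^4)$, and
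the area of $\Sigma$ in any unit ball is at most $CT^{1/10}$.
\end{lem}

\begin{proof}
If $r\ge T^{4/3}$ at some point of $\Sigma\cap D(p,T^4)$, then $\Sigma$ lies in the
sheet of radius $3T$ at this point and the result is clear. Suppose this is not the case.
Consider a subset of $\Sigma\cap D(p,T^4)$ whose points are at mutual intrinsic
distance at least $1$.

We claim that a unit ball contains at most $CT^{1/10}$ of these points. Otherwise two
of them are at Euclidean distance at most $T^{-1/30}$ and have normals with positive
scalar product. Their sheets are disjoint. So one of the two points is the first
point of some $\xi_0\in\boT$ with $u_0\le CT^{-1/30}$. Lemma \ref{layer}, with
$a=60$, $U=\eta$ and $T^{3/2}$ in place of $T$, gives $r\ge cT^{3/2}$ at this
point. This contradiction proves the claim.

The subset thus has at most $CT^{3+1/10}$ points. If $\Sigma$ left $D(p,T^4)$, it would
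contain a point at each integer distance from $p$ up to $T^4$, which is too many. The
area bound follows from the claim applied to a maximal subset.
\end{proof}

Such a component $\Sigma$ is properly embedded in the ball. It divides the ball into two
components, and one of them lies on the inner side all along $\Sigma$. From now
on, $M$ has zero flux.

\begin{lem}\label{one}
Assume that $HT^2\le1$ and that $r\ge 1$ on $D(p,T^5)$. Let $\Sigma$ be the component of
$M\cap B(x_p,T)$ containing $p$. Suppose that, in some orthonormal coordinates
$(y,z)\in\R^2\times\R$, we have $x_p=(0,T^{1/10})$ and $\Sigma\subset\{z\ge0\}$.
Then $\Sigma$ contains a graph $\Gamma$ over $\{|y|\le T/10\}$, and no point of
$\Sigma$ lies below $\Gamma$. Moreover $r\ge cT$ on $\Gamma\cap\{|y|\le T/20\}$.
\end{lem}

\begin{proof}
We find a closed curve on the lowest part of $\Sigma$, and then use that its flux
vanishes. Put $h=T^{1/10}$ and $h'=T^{1/8}$.

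\begin{fact}\label{low}
If $T/10\le|y_0|\le T/5$, then $\Sigma$ has a point with $|y-y_0|\le6h$ and $z\le 6h\log T$.
\end{fact}

Define $f$ on $[6h,T/2]$ by $f(T/2)=0$ and $-sf'(s)/\sqrt{1+f'(s)^2}=3h-2Hs^2$. Then
$$\tfrac32h\log(T/2s)\le f(s)\le 6h\log T .$$
The annular graph $z=f(|y-y_0|)$ has mean curvature $2H$ for the upward normal. If the
fact fails, the downward translates of this annulus have their boundary disjoint
from $\Sigma$. We raise them from below $\{z=0\}$. Since $2H>H$, there is no first
interior contact, so $\Sigma$ has no point below the annulus. But
$f(|y_0|)\ge\frac32h\log\frac52>h$, so $p$ is such a point. This proves Fact
\ref{low}.

Call a point of $\Sigma$ \emph{steep} if $|\nabla z|\ge1/2$ there.

\begin{fact}\label{circle}
There is $t\in[T/10,T/5]$ such that $\Sigma$ has no steep point with $z\le h'$ and $\big||y|-t\big|\le6h$.
\end{fact}

Let $\chi(y)$ be equal to $1$ for $|y|\le T/4$ and to $0$ for $|y|\ge T/2$, with
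$|\nabla\chi|\le C/T$. We multiply $\Delta z=-2HN_3$ by $(2h'-z)_+\chi^2$ and
integrate. With Lemma \ref{comp} and $H\le T^{-2}$, we get
$$
\int_{\Sigma\cap\{z<2h'\}}|\nabla z|^2\chi^2\le C\,\frac{h'^2}{T^2}\cdot T^2h'\,T^{1/10}\le CT^{1/2}.
$$
Around a steep point, $|\nabla z|\ge1/4$ on an intrinsic disk of radius $c$. So the
steep points with $z\le h'$ and $|y|\le T/4-1$ are covered by $CT^{1/2}$ unit balls. They
exclude a set of values of $t$ of measure at most $ChT^{1/2}$, which is less than
$T/10$. This proves Fact \ref{circle}.

Let $|y_0|=t$. Starting from the point given by Fact \ref{low}, we lift to $\Sigma$ the
segment from its projection to $y_0$. By Fact \ref{circle} the slope stays below $1$,
and we reach a point over $y_0$ of height at most $6h(1+\log T)<h'$. So the lowest
point of $\Sigma$ over $y_0$ exists and is not steep. As $\Sigma$ is properly embedded,
these lowest points form a smooth closed curve $\gamma$. Near $\gamma$, the surface
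is the graph of a function $f_1$ with
$$\Div\frac{\nabla f_1}{\sqrt{1+|\nabla f_1|^2}}=2H\sigma,\qquad \sigma=\pm1 .$$
Since $2Ht<1$, this equation has a solution $f_2$ on $\{|y|\le t\}$ whose graph is bounded
by $\gamma$ \cite{Se}. It satisfies $|f_2|\le h'+C$.

We claim that $\Sigma$ has no point below the graph of $f_2$. Otherwise, for some
$s>0$, the graph of $f_2-s$ touches $\Sigma$ from below at an interior point. The
points just below the contact and the points just below $\gamma$ are joined to
$\{z<0\}$ by vertical segments that miss $\Sigma$. They are therefore on the same side of
$\Sigma$, and $\Sigma$ solves the same equation at the contact as along $\gamma$. By the
strong maximum principle, $\Sigma$ contains the graph of $f_2-s$. This contradicts the
choice of $\gamma$.

Hence $\partial_\nu f_1\le\partial_\nu f_2$ on $\{|y|=t\}$, where $\nu$ is the outward normal, while the
tangential derivatives agree. On the other hand,
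$$
\int_{|y|=t}\frac{\partial_\nu f_i}{\sqrt{1+|\nabla f_i|^2}}=2H\sigma\pi t^2,\qquad i=1,2 .
$$
For $i=2$ this is the divergence theorem. For $i=1$ it says that the vertical
flux of $\gamma$ is zero. The integrand is strictly increasing in $\partial_\nu f_i$, so the normal
derivatives agree. By the Hopf lemma and analyticity, $\Sigma$ contains the graph of $f_2$. The
bound on $r$ follows from the interior estimates for the equation, since
$|f_2|\le T$ and $HT\le1$.
\end{proof}

\begin{prop}\label{flat}
Assume that $HT^2\le1$. Let $p,q\in M$ satisfy $d(p,q)>2T^{12}$ and
$|x_p-x_q|\le T^{1/20}$, and let $r\ge1$ on $D(p,T^{15})\cup D(q,T^{15})$. Suppose
that the open segment $(x_p,x_q)$ misses these two disks, and lies on the inner side of $M$ near
both of its ends. Then $r(p)\ge cT$ and $r(q)\ge cT$.
\end{prop}

\begin{proof}
Take a ball of center $x_p$ and radius between $T^3/2$ and $T^3$ whose boundary is
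transverse to $M$. Let $\Sigma_p$ and $\Sigma_q$ be the components of $M$ in this ball
that contain $p$ and $q$. They are distinct by Lemma \ref{comp}. The open segment lies in the
intersection of their inner sides, which is a mean convex domain.

As in \cite{HM} (see also \cite{MY}), we minimize area in this domain among surfaces homologous to
$\Sigma_p$ with the same boundary. We obtain a two-sided stable minimal surface $S$
whose interior misses $\Sigma_p\cup\Sigma_q$. It meets the segment at some point $y_0$. By
Schoen's curvature estimate \cite{Sc}, $S$ contains a graph $S_0$ over the disk of radius $2T$ in
$T_{y_0}S$, with height at most $CT^2/T^3\le1$.

The component of $M\cap B(x_p,T)$ containing $p$ lies on one side of $S_0$, say above.
So Lemma \ref{one} applies and gives a graph $\Gamma\subset\Sigma_p$ above $S_0$. The
point $y_0$ is below $\Gamma$ and $x_p$ is not, so $\Gamma$ meets $[y_0,x_p]$. It can
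do so only at $x_p$. Hence $r(p)\ge cT$. The argument for $q$ is the same.
\end{proof}

\section{The curvature estimate}\label{seccurv}

We now introduce the function of two points on which the proofs rest. In the
definitions that follow, we allow $H=0$. Let $Y$ be a primitive of $\omega$. For two points $p$ and $q$ we put
$$
X=x_p-x_q,\qquad L=|X|,\qquad V(p,q)=Y_p-Y_q+H\,x_q\times x_p .
$$
Then $V(p,p)=0$ and
\begin{equation}\label{dV}
d_pV(e)=(N_p-HX)\times e,\qquad d_qV(f)=-(N_q+HX)\times f .
\end{equation}
In particular $V$ does not depend on the origin, and
\begin{equation}\label{Vd}
|V|\le d(p,q)\big(1+Hd(p,q)\big).
\end{equation}
If $p$ and $q$ lie on one sheet of bounded curvature, then $V=N_q\times X+O(L^2)$. So
\begin{equation}\label{short}
|V|\le L+O(L^2),\qquad V\cdot X=O(L^3).
\end{equation}
Finally, if $x_p$, $x_m$ and $x_q$ are collinear, then
\begin{equation}\label{add}
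V(p,q)=V(p,m)+V(m,q).
\end{equation}

Suppose that the surface is connected and properly embedded in $\R^3$ or in a ball. A
\emph{chord} is a pair $p\ne q$ such that $[x_p,x_q]$ lies in the closure of the
inner side. The chord is \emph{free} if the open segment misses the surface. We will use the
following remark twice.

\medskip\noindent
$(*)$ \emph{The segment of any pair close enough to a given free chord is the union of a
chord and two short, possibly trivial, segments. Each short segment has both ends
on one sheet.}
\medskip

To obtain maxima we use the weight
$$
w_\eps=\exp\big(\sqrt{1+\eps^2|\bar x|^2}-1+\eps L\big)\ge1,\qquad \bar x=(x_p+x_q)/2 .
$$
It decreases strictly when a segment is replaced by a proper subsegment.

The first application concerns the minimal surfaces that arise as blow-up limits. We
recall two results about them. A complete embedded minimal surface of bounded curvature is
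proper \cite[Theorem 1.6]{MR1}. It also has an embedded tubular neighborhood of constant
radius \cite{MR2}.

\begin{prop}\label{chord}
Let $M$ be a connected, non-flat, properly embedded minimal surface with bounded curvature and zero
flux, and choose $N$. For every $j\ge1$ there is a free chord with $|V|>(2+L)^j$.
\end{prop}

\begin{proof}
Suppose that $|V|\le(2+L)^j$ for all free chords. Because of the tubular neighborhood,
\eqref{short} holds for all short chords. By analyticity, a chord either lies in $M$, and
then $|V|\le L$, or is a finite union of free chords. By \eqref{add}, all chords
then satisfy $|V|\le CL(2+L)^j$.

There is a chord with $|V|>L$. Indeed, take a non-umbilic point and the principal
direction in which $M$ bends towards the inner side, with curvature $\kappa_0>0$. Consider the
geodesic of small length $s$ centered at this point in this direction. Its ends form a chord
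with $L=s-\kappa_0^2s^3/24+O(s^4)$. The unit vector $N\times\gamma'$ along this geodesic $\gamma$ has zero
derivative at the center, so $|V|=s+O(s^5)$.

Let $\phi(s)=V_0\log(1+s/V_0)$, with $V_0$ so large that $\phi(|V|)>L$ for this chord.
The function $\phi$ is increasing and subadditive, and $\phi(s)\le s$. The supremum $F$ of
$\phi(|V|)/L$ over all chords satisfies $1<F<\infty$.

For small $\eps$, the ratio $\phi(|V|)/(Lw_\eps)$ attains its maximum $F_\eps$ at some chord, and
$F_\eps\to F$ as $\eps\to0$. This chord is free, since otherwise one of its two parts would have a larger
ratio by \eqref{add}. By $(*)$, \eqref{short} and $F_\eps>1$, the function
$\phi(|V|)/F_\eps-Lw_\eps$ has there a local maximum, equal to $0$, among \emph{all} pairs. As
$\eps\to0$, the values of $L$ and $|V|$ at this chord stay in a compact subset of $(0,\infty)$. Also
$w_\eps\to1$ there, and the first and second derivatives of $w_\eps$ tend to $0$.

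The conditions written below involve only $X$, $V$ and the two normals. We may
therefore pass to a subsequential limit and write them for $Z=\phi(|V|)/F-L$. We
put
$$
N=N_p,\quad N'=-N_q,\quad \nu=V/|V|,\quad y=1+|V|/V_0,\quad t=\phi'(|V|)/F<1/y .
$$
By \eqref{dV}, the first order conditions are
$$
X/L=bN+t\,\nu\times N=b'N'-t\,\nu\times N'.
$$
Here $b,b'\ge0$ because we have a chord, and $b,b'>0$ because $t<1$. We identify
$\nu^\perp$ with $\mathbb C$ and write $\perp$ for the projection onto it. Then
$(X/L)_\perp=(b+it)N_\perp=(b'-it)N'_\perp$. Both $b$ and $b'$ solve
$$(X\cdot\nu)^2/b^2+|X_\perp|^2/(b^2+t^2)=L^2,$$
so $b=b'$. Thus $N'=\boR N$, where $\boR$ is the rotation about $\nu$ of angle
$2\theta$, with $\tan\theta=t/b$. Writing $n=(N\cdot\nu)^2$, we have $b^2=1-t^2(1-n)$ and
$b^2+t^2=1+t^2n$.

We add the second variations of $Z$ in the directions $(e_i,\boR e_i)$, where $(e_1,e_2)$ is
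an orthonormal basis of $T_pM$. The second derivatives of $X$ and $V$ cancel, because
$x$ and $Y$ are harmonic. The first derivatives are $X_i=(I-\boR)e_i$ and
$V_i=(I+\boR)(N\times e_i)$. They satisfy $X_i\cdot X/L=t\,V_i\cdot\nu$ and
\begin{gather*}
\sum(V_i\cdot\nu)^2=4(1-n),\qquad \sum|(V_i)_\perp|^2=4(1+n)\cos^2\theta,\\
\sum|X_i|^2=4(1+n)\sin^2\theta .
\end{gather*}
So a quarter of the sum of the second variations is
$$
(1-n)\frac{\phi''}{F}+\frac{t}{|V|}(1+n)\cos^2\theta-\frac{(1+n)\sin^2\theta-t^2(1-n)}{L}.
$$
Put $\kappa=|V|\phi'/\phi<1$. Since $Z=0$, we have $t/L=\kappa/|V|$. After division by
$t/|V|$, the expression above becomes
$$
(1-n)\Big(\frac{1-t^2}{1+t^2n}-\frac{y-1}{y}\Big)+(1-\kappa)\,\frac{n\big(2-t^2(1-n)\big)}{1+t^2n}.
$$
Since $t<1/y$, we have $\frac{1-t^2}{1+t^2n}>\frac{y^2-1}{y^2+1}\ge\frac{y-1}{y}$. The sum is
therefore positive, which is impossible at a maximum.
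\end{proof}

We can now state the curvature estimate.

\begin{thm}\label{curv}
There is a universal constant $c>0$ such that, on every compact $H$-surface $M$ with zero flux,
$$r(p)\ge \frac cH\,\min\big(1,H\,d(p,\partial M)\big)^4 .$$
In particular $|A|(p)\le c^{-1}\max\big(H,\,H^{-3}d(p,\partial M)^{-4}\big)$.
\end{thm}

We first treat the case in which the curvature is almost maximal at the point considered.

\begin{prop}\label{weak}
There is $H_0\in(0,1)$ such that no compact $H$-surface with zero flux and $H\le H_0$ has a point
$o$ with $r(o)\le16$ and $r\ge1$ on $D(o,H^{-3/4})$.
\end{prop}

\begin{proof}
We consider a sequence of such surfaces with $H\to0$ and $x_o=0$. We omit the
index, and all assertions hold for $H$ small. Put $R=H^{-3/4}$ and $\boD=D(o,3R/4)$.
By \eqref{Vd}, $|V|\le 2d(p,q)$ for $p,q\in\boD$.

\begin{fact}\label{limit}
A subsequence of the pointed surfaces converges to a non-flat, properly embedded
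minimal surface $M_\infty$ with bounded curvature and zero flux. No other sheet of $\boD$ converges to
$M_\infty$ from the inner side. Every compact set disjoint from $M_\infty$ is eventually disjoint
from $\boD$.
\end{fact}

First, there are no points $(p,q)\in\boT$ with $d(o,p)$ bounded, $q\in\boD$ and $u\to0$. Indeed,
Lemma \ref{layer} with $a=1$, $U=\eta$ and $T=\min(\eta/u,R/10)$ would give
$r(p)\to\infty$, whereas $r(p)\le16+d(o,p)$. This gives the second assertion.

The pointed limit is a complete minimal immersion with $|A|\le1$. It is not flat since
$r(o)\le16$. Any two of its sheets are locally disjoint or equal, so it covers a complete embedded
surface $M_\infty$. This surface is proper, hence two-sided. All the sheets of the covering
thus have the same normal, and the covering is trivial by the previous paragraph. So loops of
$M_\infty$ lift to the approximating surfaces, and $M_\infty$ has zero flux.

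Finally, suppose that points of $\boD$ converge to a point outside $M_\infty$. The limit based at these points is
a proper minimal surface disjoint from $M_\infty$. By the strong half-space theorem
\cite{HM}, both surfaces are planes, which is false. This proves Fact \ref{limit}.

\medskip
We fix $\delta=10^{-4}$, $k=\delta/2$ and a large constant $V_*$. The conditions imposed on
$V_*$ below are all universal. Proposition \ref{chord} gives a free chord of $M_\infty$ with
$|V|>(2+L)^j$, where $j$ is large in terms of $V_*$. We join two points of $M$ that converge to its
ends, and we remove $\boD$ from this segment. Let $\sigma_0$ be the component containing the
midpoint.

By Fact \ref{limit}, the ends of $\sigma_0$ lie on the sheets at these two
points and converge to the ends of the chord. Moreover $\sigma_0$ leaves both sheets on the inner side.
Proposition \ref{flat} applies with $T=|V|^{1/100}$ and gives
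$r\ge c_0|V|^{1/100}$ at both ends, where $c_0$ is the constant of that proposition.

The inner normal line at the first end therefore meets the sheet at the second end within distance
$2L$. This defines an opposite point $\xi_0\in\boT$, at which $V$ differs from its value on $\sigma_0$ by at most $CL$. For
$j$ large we have, at $\xi_0$,
$$
\rho\ge\frac{c_0}2|V|^{1/100}\qquad\text{and}\qquad\Phi:=\frac{|V|^k-V_*^k}{u}\ge1 .
$$
Note also that $|V(\xi_0)|$ stays bounded as $H\to0$.

A path of $\boT$ starting at $\xi_0$ is called \emph{admissible} if its length is at most
$H^{-2/3}$ and if $|V|\ge V_*/2$ and $u\le|V|^\delta$ along it. All points $(p,q)$ of such a path
are opposite and satisfy $p,q\in D(o,R/4)$. In particular $|V|\le R$ along it.

\begin{fact}\label{adm}
Along an admissible path, $\rho\ge c_0|V|^{1/100}$.
\end{fact}

By continuity, we may assume that $\rho\ge\frac{c_0}2|V|^{1/100}$ along the path and prove the
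inequality at its endpoint. It follows from Proposition \ref{flat} with $T=|V|^{1/100}$,
provided that the open segment of the endpoint misses $D(o,R/2)$. We show that otherwise
$\boD$ would meet $\sigma_0$.

Suppose that the open segment of a point $\xi=(p,q)$ of the path contains a point
$m\in D(o,2R/3)$. Put $T'=|V(\xi)|^{1/300}$. Over the disk of radius $2T'$ in $T_pM$, the sheets at
$p$ and $q$ are graphs of height at most $u+1$, and $2(u+1)\le T'^{1/10}$. The component of $M\cap B(x_m,T')$
containing $m$ is trapped between them. By Lemmas \ref{one} and \ref{comp}, it contains a graph
$\Gamma\subset D(m,T'^4)$ over a disk of radius $T'/10$. This graph lies between the two sheets.
So it meets the open segment of each point of the path within distance $T'/50$ of $\xi$ along the path. If $\xi_0$
is one of these points, it also meets $\sigma_0$.

We can thus move back along the path by $T'/50$, while the distance from $m$ to $o$ increases by at most
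$T'^4$. Since $T'\le H^{-1/400}$, the total increase over the whole path is at most
$CH^{-2/3-3/400}<R/6$. Starting from $m\in D(o,R/2)$, we end with a point of $D(o,2R/3)$ on
$\sigma_0$. This contradicts the definition of $\sigma_0$ and proves Fact \ref{adm}.

\begin{fact}\label{step}
Let $\xi$ be the endpoint of an admissible path of length at most $H^{-2/3}/2$, with
$\Phi(\xi)\ge1$ and $|V(\xi)|\le H^{-3/5}$. Then $\Phi(\xi)\le C/H$. Moreover the path has an
admissible extension, of additional length at most $H^{-3/5}$, whose endpoint $\xi'$ satisfies
$\Phi(\xi')\ge(1+c)\Phi(\xi)$ and $|V(\xi')|\le H^{-3/5}$.
\end{fact}

Write $v=|V(\xi)|$. Then $v>V_*$ and $u(\xi)\le v^k$. By \eqref{dV}, $|dV|\le4|dp|$ along
admissible paths. So every extension of length at most $v/10$ on which $u\le v^\delta/2$ is
admissible. By Fact \ref{adm}, Lemma \ref{layer} applies at $\xi$ with $a=4/\delta$,
$U=v^\delta/2$ and $T=v/10$. It gives $\rho(\xi)\ge cv$. Now \eqref{harn} yields
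\begin{equation}\label{key}
Hv^2\le Cu(\xi)\le Cv^k .
\end{equation}
Hence $\Phi(\xi)\le C/H$ and $v\le CH^{-1/(2-k)}\le H^{-3/5}/2$.

Consider the disk of $\boT$ of center $\xi$ and radius $c_1v$. By \eqref{harn}, we can choose $c_1<1/10$
independent of $V_*$ so that $u\le2u(\xi)$ on this disk. Dilate it by $1/v$ and let $V_*\to\infty$. By
\eqref{key}, the limits are minimal disks. By \eqref{jac}, $u/u(\xi)$ tends to a superharmonic
function. By \eqref{dV}, $V/v$ tends to a map $W$ with $dW=2N\times dx$. This map is harmonic and conformal, so
$$
\Delta|W|^k=k|W|^{k-2}\big(8+(k-2)\,|\nabla|W||^2\big)\ge4k^2|W|^{k-2}.
$$
We have $\Phi(\xi)u(\xi)\le v^k$. So, if $V_*$ is large enough, the function
$$|V|^k-V_*^k-\Phi(\xi)\,u$$
has Laplacian at least $cv^{k-2}$ on the disk. It vanishes at $\xi$. Comparing it with a multiple of the squared
Euclidean distance to the center, we find a point $\xi'$ of the disk where it is at least $cv^k$. Since
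$v^k\ge\Phi(\xi)u(\xi')/2$, we get $\Phi(\xi')\ge(1+c/2)\Phi(\xi)$. Finally $|V(\xi')|\le 2v$, which proves
Fact \ref{step}.

We apply Fact \ref{step} repeatedly, starting from $\xi_0$. After $C\log(1/H)$ steps, the length of
the path is still less than $H^{-2/3}/2$, while $\Phi$ exceeds the upper bound of Fact
\ref{step}. This contradiction ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curv}]
We may assume that $H=1$. Let $t_0=\frac12\min(1,d(p,\partial M))$. Let $o$ minimize
$r(\cdot)/(t_0-d(p,\cdot))^4$ on the open disk of center $p$ and radius $t_0$. Call the minimum $\theta$,
and put $t=t_0-d(p,o)$ and $s=r(o)/16=\theta t^4/16$. Then $r\ge s$ on $D(o,t/2)$.

After a dilation by $1/s$, the mean curvature is $s\le\theta$ and $r(o)=16$. Moreover $r\ge1$ on the disk of center $o$ and
radius $t/2s=\theta^{-1/4}s^{-3/4}$. Proposition \ref{weak} implies that $\theta>H_0$. Hence
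$r(p)\ge\theta t_0^4\ge H_0t_0^4$.
\end{proof}

\section{A radius estimate and a uniqueness result}\label{secrad}

With the curvature under control, a second maximum principle on chords bounds the size of the
surface.

\begin{thm}\label{rad}
There is a universal constant $R_0$ such that every compact $H$-surface $M$ with zero flux and
nonempty boundary satisfies $d(p,\partial M)\le R_0/H$ for all $p\in M$.
\end{thm}

\begin{proof}
Suppose not. By Theorem \ref{curv}, after dilations, there are a fixed $H>0$ and a sequence of such
surfaces $M$ with points $o$ such that $x_o=0$ and $r\ge1$ on $D(o,T^5)$, where $T\to\infty$. We omit
the index again, and constants may now depend on $H$. A subsequence converges to a complete immersed surface $M_\infty$
of mean curvature $H$. We will show that $M_\infty$ is a sphere. This is a contradiction, because $M$ would
then be closed.

Let $\Sigma$ be the component of $M\cap B(0,T)$ containing $o$. By Lemma \ref{comp} and \eqref{Vd},
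$|V|\le CT^8$ on $\Sigma\times\Sigma$. We consider the chords of $\Sigma$ contained in
the closure of $B(0,T-2)$. A free chord of length less than some $c>0$ has both ends on one sheet. Indeed, it would
otherwise give an opposite point of $\boT$ with $u\le2L$, contrary to \eqref{harn}. In particular, near $o$ the
inner side of $\Sigma$ contains a collar of fixed width.

Put $G=V\cdot X$. From \eqref{dV}, for $e\in T_pM$ and $f\in T_qM$, we compute
\begin{gather}
d_pG(e)=(V+X\times N_p)\cdot e,\qquad \Delta_pG=-2H\,V\cdot N_p,\label{G1}\\
d_qd_pG(e,f)=\big((N_p-N_q-HX)\times f\big)\cdot e .\label{G2}
\end{gather}
The function $G$ is symmetric in $p$ and $q$.

The largest principal curvature is at least $H$. So near the base point of $M_\infty$ there is an open set of pairs
that are limits of chords of $\Sigma$. Suppose that $G$ vanishes on this set. When the two tangent planes are
distinct, the vectors $f\times e$ span $\R^3$, and \eqref{G2} gives $N_p-Hx_p=N_q-Hx_q$. So $N-Hx$ is
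constant on an open set, and $M_\infty$ is a sphere by analyticity.

It remains to exclude the case where $G\ne0$ at one of these pairs. A reflection changes the sign of $G$,
so we may assume that $G>0$ there.

\medskip
Take $\eps=T^{-1/2}$ and let $F$ be the maximum of $G/(L^2w_\eps)$ over our chords. It exists by
\eqref{short}, and it is bounded below by a positive constant. Since $G/L$ is additive by \eqref{add}, a maximizing chord
is free. Its length is bounded below, by \eqref{short}. It does not reach $\partial B(0,T-2)$, since the ratio
is at most $CT^8e^{-\sqrt T}$ there. By $(*)$ and \eqref{short}, the function
$$Z=G-\Psi,\qquad \Psi=FL^2w_\eps,$$
has at this chord a local maximum, equal to $0$, among all pairs. We put $\mu=G/L^2\ge F$ at this chord.

We view $\Psi$ as a function on $\R^3\times\R^3$. It satisfies
$$X\cdot\nabla_p\Psi\ge\Psi(2+\eps L/2),\qquad |D^2\Psi|\le C\Psi(1/L+\eps)^2 .$$
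By \eqref{G1}, there is $s\in\R$ such that
\begin{equation}\label{first}
V+X\times N_p-\nabla_p\Psi=sN_p,\qquad \Delta_pZ=-2Hs-\tr_{T_pM}D^2_p\Psi\le0 .
\end{equation}
We take the scalar product of the first equation with $X$. Since $X\cdot N_p\ge0$, we get
$-s\ge\Psi(1/L+\eps/2)$. The inequality in \eqref{first} then gives $1/L+\eps\ge c$, so $L$ is bounded. It also
shows that $s/\mu$ is bounded, and hence so is $V/\mu$. The same holds with $p$ and $q$ exchanged.

We divide by $\mu$ and pass to a subsequential limit, in which the first and second derivatives of $\Psi/\mu$
become those of $L^2$. We keep the names $X$ and $L$, and we denote by $\tau\ge0$, $N$, $N'$ and $U$ the limits of
$1/\mu$, $N_p$, $-N_q$ and $V/\mu-2X$. Then $U\cdot X=-L^2$ and
$$
U+\tau X\times N=-\frac Lb\,N,\qquad U-\tau X\times N'=-\frac L{b'}\,N',
$$
where $b=N\cdot X/L$ and $b'=N'\cdot X/L$ are positive. We identify $X^\perp$ with $\mathbb C$. Then
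$$U_\perp=-\frac Lb(1+i\tau b)N_\perp=-\frac L{b'}(1-i\tau b')N'_\perp .$$
The function $(b^{-2}+\tau^2)(1-b^2)$ is strictly decreasing on $(0,1]$, so $b=b'$. Thus $N'=\boR N$, where
$\boR$ is the rotation about $X$ of angle $2\theta$, with $\tan\theta=\tau b$.

Put $\ell=HL/2b>0$. By \eqref{first}, both $\Delta_pZ/\mu$ and $\Delta_qZ/\mu$ tend to $4\ell-4$. By
\eqref{G2}, the mixed second derivative of $Z/\mu$ tends to
$$
Q(e,f)=2\,e\cdot f+\tau\big((N+N'-HX)\times f\big)\cdot e .
$$
The second order condition gives $Q(e_1,f_1)+Q(e_2,f_2)\le4-4\ell$ for all orthonormal bases $(e_1,e_2)$ of $N^\perp$ and
$(f_1,f_2)$ of $N'^\perp$. We extend all products complex bilinearly and put $E=e_1+ie_2$ and
$E'=\overline{\boR E}$. Letting the basis $(\boR e_1,\boR e_2)$ rotate, we obtain
\begin{equation}\label{last}
|Q(E,E')|\le 4-4\ell<4 .
\end{equation}

To compute this number, we choose direct coordinates with $X=(0,0,L)$ and $N=(\beta,0,b)$, and we take
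$E=(b,i,-\beta)$. Then $E\times N=iE$ and $N'\times E'=iE'$. A direct computation gives
\begin{align*}
E\cdot E'&=(1+b^2)\cos2\theta+\beta^2+2ib\sin2\theta=2\cos^2\theta\,(1+i\tau b^2)^2,\\
X\cdot(E'\times E)&=L\big(2ib\cos2\theta-(1+b^2)\sin2\theta\big)=2iLb\cos^2\theta\,(1+i\tau)(1+i\tau b^2).
\end{align*}
Therefore
\begin{align*}
Q(E,E')&=2(1+i\tau)\,E\cdot E'-\tau H\,X\cdot(E'\times E)\\
&=4\cos^2\theta\,(1+i\tau)(1+i\tau b^2)\big(1+i\tau b^2(1-\ell)\big).
\end{align*}
The last factor has modulus at least $1$. By the Cauchy--Schwarz inequality,
$$|1+i\tau|\,|1+i\tau b^2|\ge1+\tau^2b^2=1/\cos^2\theta .$$
So $|Q(E,E')|\ge4$, which contradicts \eqref{last}.
\end{proof}

Theorems \ref{curv} and \ref{rad} together give the two inequalities announced in the introduction. We
conclude with the uniqueness result.

\begin{thm}\label{uni}
A complete connected surface embedded in $\R^3$ with nonzero constant mean curvature and zero flux is a
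round sphere.
\end{thm}

\begin{proof}
If the surface is not compact, it contains a smooth compact connected domain with nonempty boundary whose interior
contains an intrinsic disk of radius $2R_0/H$. This contradicts Theorem \ref{rad}. So the surface is compact, and it
is a sphere by Alexandrov's theorem \cite{Al}.
\end{proof}

The same argument gives a local statement. On a complete $H$-surface other than a sphere, every
intrinsic disk of radius $3R_0/H$ contains a loop with nonzero flux.

The cylinder shows that the condition on the flux cannot be dropped. Its universal cover shows that
embeddedness is needed, and the helicoid shows that $H\neq0$ is needed. Our arguments do not classify minimal
surfaces with zero flux, and we do not claim that the exponent $4$ in Theorem \ref{curv} is optimal.

\end{document}
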